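\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\bfa{{\mathbf a}}\def\bfb{{\mathbf b}}\def\bfc{{\mathbf c}}\def\bfn{{\mathbf n}}
\def\bfu{{\mathbf u}}\def\bfv{{\mathbf v}}\def\bfx{{\mathbf x}}\def\bfy{{\mathbf y}}
\def\bfz{{\mathbf z}}
\def\calC{{\mathcal C}}\def\calF{{\mathcal F}}\def\calQ{{\mathcal Q}}
\def\calS{{\mathcal S}}\def\calX{{\mathcal X}}\def\calY{{\mathcal Y}}
\def\dbQ{{\mathbb Q}}\def\dbR{{\mathbb R}}\def\dbZ{{\mathbb Z}}
\def\grJ{{\mathfrak J}}\def\grS{{\mathfrak S}}\def\grM{{\mathfrak M}}\def\grm{{\mathfrak m}}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\newcommand{\val}[1]{\langle #1\rangle}

\begin{document}
\title[Diagonal forms with small coefficients]{The asymptotic formula for diagonal forms\\ with small random coefficients}
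\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study diagonal forms of degree $k$ whose coefficients are bounded by an arbitrarily small power of the size of the variables. With $O(k(\log k)^2)$ variables, almost all such forms obey the Hardy--Littlewood asymptotic formula for almost all integers, and obey the corresponding lower bound, with the predicted constant, for all integers. Earlier methods need of order $k^2$ variables in this range.
\end{abstract}
\maketitle

\section{Introduction}
For large exponents $k$, the asymptotic formula in Waring's problem rests on Vinogradov's mean value theorem, and consequently requires of order $k^2$ summands. The same is true for other diagonal forms. Given integers $c_1,\ldots,c_s$, let $R_\bfc(n)$ be the number of solutions of
\begin{equation}\label{1.1}
c_1x_1^k+\ldots+c_sx_s^k=n
\end{equation}
in integers $1\le x_j\le P$. When no $c_j$ vanishes and $s>2k$, the circle method predicts that $R_\bfc(n)$ is close to $\grS_\bfc(n)\grJ_\bfc(n)$. Here
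$$\grS_\bfc(n)=\sum_{q=1}^\infty\sum_{\substack{a=1\\(a,q)=1}}^q e(-an/q)\prod_{j=1}^s\frac{S(q,c_ja)}{q},\qquad
\grJ_\bfc(n)=\int_\dbR e(-\beta n)\prod_{j=1}^sv(c_j\beta)\d\beta,$$
where $e(z)=e^{2\pi iz}$ and
$$S(q,a)=\sum_{x=1}^qe(ax^k/q),\qquad v(\beta)=\int_0^Pe(\beta\xi^k)\d\xi.$$
The sharp form of Vinogradov's theorem \cite{BDG,Woo} confirms the prediction when $s$ is about $k^2$, and half as many variables suffice for almost all $n$.

Br\"udern and Dietmann \cite{BD} drew attention to the difficulty of doing significantly better, even on average over $\bfc$. For $n=0$ they succeeded with $3k+2$ variables, but only when the coefficients range up to $P^{2k}$ or beyond. We show that nearly linearly many variables suffice when the coefficients range up to any fixed power of $P$, however small.

\begin{theorem}\label{theorem1.1}
There is an absolute constant $C$ with the following property. Let $k\ge3$, $s\ge Ck(\log k)^2$ and $0<\theta\le1$. Then there exists $\delta>0$ such that, when $P$ is large and $A=P^\theta$, all but $O(A^sP^{-\delta})$ of the integral vectors $\bfc$ with $0<|c_j|\le A$ satisfy both
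\begin{equation}\label{1.2}
\sum_{n\in\dbZ}|R_\bfc(n)-\grS_\bfc(n)\grJ_\bfc(n)|\le P^{s-\delta}
\end{equation}
and
\begin{equation}\label{1.3}
R_\bfc(n)\ge\grS_\bfc(n)\grJ_\bfc(n)-A^{-1}P^{s-k-\delta}\qquad\text{for every }n\in\dbZ.
\end{equation}
\end{theorem}

The values of the form lie in an interval of length $O(AP^k)$, so the natural size of the main term is $A^{-1}P^{s-k}$. By (\ref{1.2}), the asymptotic formula holds with a power saving for all but $O(AP^{k-\delta/2})$ integers $n$. By (\ref{1.3}), it can fail at the remaining integers only through a surplus of solutions. A form in $k$ variables misses almost every integer of the interval, so the condition on $s$ is within a factor $O((\log k)^2)$ of the truth. The theorem does not give the upper bound for a prescribed $n$, such as $n=0$, and it does not treat a fixed form as $P\to\infty$. The number $\delta$ comes from a compactness argument, and we do not compute it.

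Two lines of earlier work need only linearly many variables. Chow and Dietmann \cite{CD} recently proved that $G(k)\ll k$ in Waring's problem, and Davidson \cite{Dav} has reduced the constant. The method of \cite{CD} gives a lower bound of the right order for the number of representations. However, it confines the variables to a set of very small density with prescribed factorisations, and so discards nearly all solutions. The averaging arguments of \cite{BD}, and those of Browning, Le Boudec and Sawin \cite{BLS} for general forms, do give asymptotic formulae. They regard the equation as a lattice point problem in the coefficients, the lattice having determinant about $P^k$. When $\theta<k/s$, this determinant exceeds the total number of coefficient vectors. We know of no previous result like Theorem \ref{theorem1.1} in which $s$ is $o(k^2)$ and independent of $\theta$.

Our proof uses entropy in place of a mean value estimate. Suppose that many forms concentrate their values on unduly small sets. We evaluate several of them at one random point. Since the value is linear in the coefficients, additive relations among the forms are inherited by their values. After some conditioning, the values then resemble the uniform distribution on an approximate group, though with an error too large to be useful. We halve this error by forming a much longer system from copies of the original one, and conditioning again. Repetition removes the error altogether, while revealing little about the original variables. In the limit, too many $k$-th powers lie in a progression of bounded rank, and the determinant method rules this out.

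The device of improving an estimate by passing repeatedly to a longer system assembled from copies was used in the circle method by Br\"udern and Wooley \cite{BW}. The entropy calculus for sums is that of Tao \cite{Tao}, and the iterative reduction of an entropic doubling constant is the strategy of Gowers, Green, Manners and Tao \cite{GGMT}. Conditioning to secure approximate independence is also a familiar technique (see \cite{RT}).

We count powers in progressions in \S2. In \S3 we introduce the approximate structure just mentioned, and in \S4 we sharpen it and deduce that the values of a typical form are well spread. A short application of the circle method in \S5 then gives Theorem \ref{theorem1.1}.

Throughout, $k\ge3$ and $0<\theta\le1$ are fixed, $P$ is large, and
$$A=P^\theta,\qquad N=k+\theta,\qquad X=AP^k=P^N.$$
We write $|\bfz|$ for the maximum norm, $p$ for a prime, and $\eps$ for an arbitrarily small positive number. Unless we say otherwise, implicit constants may depend on any parameter that is held fixed as $P\to\infty$.

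\section{Powers in progressions}
Our only arithmetic input in \S\S3 and 4 is the following estimate. Its proof is a form of the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB2002}. We filter by order of vanishing, as do Corvaja and Zannier \cite{CZ}, and we find a non-vanishing determinant with Gallagher's larger sieve \cite{Gal}, in the spirit of Walsh \cite{Wal}.

\begin{lemma}\label{lemma2.1}
Let $g_0,\ldots,g_\rho$ be integers, and let $L_1,\ldots,L_\rho\ge1$. Let $\calX$ be the set of integers $x\in[1,P]$ for which
\begin{equation}\label{2.1}
x^k=g_0+g_1n_1+\ldots+g_\rho n_\rho
\end{equation}
has an integral solution with $|n_l|\le L_l$. Then $|\calX|\ll P^\eps(L_1\cdots L_\rho)^{1/k}$, where the implicit constant depends only on $k$, $\rho$ and $\eps$.
\end{lemma}

\begin{proof}
We may suppose that $L_1\cdots L_\rho\le P^k$ and that $\calX$ is not empty. Put $U=\lceil P^\eps\rceil$ and expand each $n_l$ in base $U$. This replaces (\ref{2.1}) by an equation of the same shape in $r$ variables bounded by $U$, where $U^r\le U^\rho L_1\cdots L_\rho$. In particular $r=O(1)$. For each $x\in\calX$, fix a solution $\bfn=\bfn(x)$ of the new equation. Put
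$$Q=P^{2\eps}U^{(r+1)/k}.$$
Since $\eps$ is arbitrary, it is enough to prove that $|\calX|\ll QP^{3\eps}$.

Give $x$ weight $1$ and each $n_l$ weight $k$. For a non-empty set $\calY\subseteq\calX$, let $V_j$ be the $\dbQ$-vector space of functions on $\calY$ spanned by the monomials in $x$ and $\bfn(x)$ of weight at most $j$. By (\ref{2.1}), the monomials in which $x$ has exponent less than $k$ already span $V_j$. Write $h(j)=\dim V_j$ and $\sigma(D)=\sum_{0\le j<D}h(j)$, so that $1\le\sigma(D)\le kD^{r+1}$ for $D\ge1$. If $Dh(D)>(r+2)\sigma(D)$, then $\sigma(D+1)>(1+(r+2)/D)\sigma(D)$. Over a long range of $D$, this would force growth of order $D^{r+2}$. There is therefore a constant $D_1$, independent of $\calY$, such that some integer $D$ satisfies
\begin{equation}\label{2.2}
k(r+2)/\eps\le D\le D_1\quad\text{and}\quad Dh(D)\le(r+2)\sigma(D).
\end{equation}

Start with $\calY=\calX$. Whenever a non-zero element of $V_{D_1}$ vanishes on a proportion at least $1/\log P$ of $\calY$, replace $\calY$ by its zero set. This lowers $h(D_1)$, so the process stops after $O(1)$ steps, with $|\calY|\ge|\calX|(\log P)^{-O(1)}$. Fix this $\calY$, choose $D$ as in (\ref{2.2}), and write $h=h(D)$ and $\sigma=\sigma(D)$. We suppose that $|\calY|\ge QP^{2\eps}$ and seek a contradiction.

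Choose monomials $m_1,\ldots,m_h$, with exponent of $x$ less than $k$, such that for each $j\le D$ the first $h(j)$ have weight at most $j$ and form a basis of $V_j$. Their weights sum to at most $Dh-\sigma\le(r+1)\sigma$, and $kh\le\eps\sigma$. For $(x_1,\ldots,x_h)\in\calY^h$, the integer $\Delta=\det(m_i(x_j))$ therefore satisfies
\begin{equation}\label{2.3}
|\Delta|\le h!\,P^{kh}U^{(r+1)\sigma/k}<Q^\sigma.
\end{equation}
On choosing the points one at a time, we see from the construction of $\calY$ that $\Delta$ vanishes for a proportion at most $h/\log P$ of the tuples. A non-zero value of $\Delta$ has $O(\log P)$ prime factors. Hence there is a prime $q\le(\log P)^3$ that divides $\Delta$ for only a proportion $O(1/\log P)$ of the tuples.

Fix a non-zero value $\Delta_0$ of $\Delta$, and let $p\ge Q$ be a prime not dividing it. Let $\Lambda_j$ be the span of $m_1,\ldots,m_{h(j)}$ over the local ring $\dbZ_{(p)}$. By Cramer's rule, multiplication by $x-\xi$ maps $\Lambda_{j-1}$ into $\Lambda_j$ for $\xi\in\dbZ$ and $1\le j\le D$. The minor of this map formed from the first $h(j-1)$ coordinates is, up to sign, a monic polynomial in $\xi$. Call $(p,\xi)$ \emph{admissible} when these $D$ minors are units. Only $O(1)$ primes $p\ge Q$, and $O(1)$ classes $\xi$ for each remaining prime, fail to be admissible. For an admissible pair,
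$$\Lambda_D\supseteq(x-\xi)\Lambda_{D-1}\supseteq\ldots\supseteq(x-\xi)^D\Lambda_0$$
is a chain of direct summands of ranks $h(D),h(D-1),\ldots,h(0)$. Suppose that $x_1,\ldots,x_h$ are all congruent to $\xi$ modulo $p$. Computing $\Delta$ in a basis adapted to the chain, we find that $p^\sigma\mid\Delta$. By (\ref{2.3}), it follows that $\Delta=0$.

Now divide $\calY$ into cells according to the class of $(x,\bfn(x))$ modulo $q$. There are at most $q^{r+1}$ cells, so at least half of $\calY$ lies in cells $\calC$ with $|\calC|\ge QP^\eps$. Suppose that such a cell meets $\nu(p)$ classes modulo $p$. Summing over $Q\le p\le QP^\eps$ and counting the prime factors of differences of elements of $\calC$, we obtain
$$\sum_p\Bigl(\frac{|\calC|^2}{\nu(p)}-|\calC|\Bigr)\log p\le|\calC|^2\log P.$$
Thus $\sum_p(\log p)/\nu(p)\le\log P+O(1)$, whereas $\sum_p(\log p)/p=\eps\log P+O(1)$. Choose $p$ at random with weights $(\log p)/p$, and then choose $\xi$ uniformly modulo $p$. By Cauchy's inequality, the cell meets the class $\xi$ with probability at least $\eps/2$. The inadmissible pairs have probability $o(1)$. So for some admissible $(p,\xi)$, the cells meeting the class $\xi$ contain a proportion at least $\eps/5$ of $\calY$. Some $h$-tuple drawn from these cells has $q\nmid\Delta$. Move each of its points, within its own cell, into the class $\xi$. This does not change $\Delta$ modulo $q$, but it makes $\Delta$ vanish. This is the required contradiction.
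\end{proof}

When $\bfz\in\dbZ^m$ and $|\bfz|\le P^k$, define $T(\bfz)$ by requiring that $\bfa\cdot\bfz=0$ have exactly $A^m/T(\bfz)$ integral solutions with $|\bfa|\le2A$. The box principle shows that $1\ll T(\bfz)\ll X$. It is important in the next lemma that $B$ does not depend on $m$.

\begin{lemma}\label{lemma2.2}
There is a number $B=B(k,\theta)$ and, for each fixed $m$, a collection of $O(P^B)$ sets of integers with the following property. Whenever $\bfz\in\dbZ^m$ and $|\bfz|\le P^k$, some member $\calQ$ of the collection contains every coordinate of $\bfz$, and each translate of $\calQ$ contains $x^k$ for only $O(P^\eps T(\bfz)^{1/N})$ integers $x\in[1,P]$.
\end{lemma}

\begin{proof}
When $\bfz=\mathbf 0$ take $\calQ=\{0\}$. Otherwise write $T=T(\bfz)$, and let $\Lambda$ be the lattice of integral points in the real span of the solutions counted above. Its rank is $m-\rho$ with $\rho\ge1$, and its successive minima are $O(A)$. Hence $A^m/T\ll A^{m-\rho}/\det\Lambda$, so that
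$$1\le\det\Lambda\ll TA^{-\rho}.$$
In particular $\rho\le2+k/\theta$. The integral vectors orthogonal to $\Lambda$ form a lattice of rank $\rho$ with the same determinant (see \cite[Lemma 1]{HB1984}), and this contains $\bfz$. A reduced basis $\bfn_1,\ldots,\bfn_\rho$ of this lattice satisfies $|\bfn_1|\cdots|\bfn_\rho|\ll T/A$, and $\bfz=\sum g_l\bfn_l$ with integers $g_l\ll P^k$. Take
$$\calQ=\{g_1n_1+\ldots+g_\rho n_\rho:\ n_l\in\dbZ,\ |n_l|\le|\bfn_l|\}.$$
There are $O(P^{2k\rho})$ such sets of rank $\rho$. Since $T\ll X$, we have $(T/A)^{1/k}\ll T^{1/N}$, and Lemma \ref{lemma2.1} completes the proof.
\end{proof}

\section{Flat systems}
In this section and the next, $P$ runs through a sequence tending to infinity, on which we fix a non-principal ultrafilter. A \emph{random variable} means a sequence of random variables, one for each $P$, taking $P^{O(1)}$ values. Statements about laws and independence hold for each $P$, and lengths of vectors do not depend on $P$. We write $H(Z)$ for the limit along the ultrafilter of the Shannon entropy of $Z$, with logarithms taken to base $P$. Conditional entropy $H(Z\mid Z')$ and mutual information $I(Z;Z')$ are normalised in the same way.

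We recall three standard inequalities (see \cite{Tao} and \cite[Appendix A]{GGMT}), all of which may be applied conditionally. If $Z$ is a function of $Z_1$ and also a function of $Z_2$, then
\begin{equation}\label{3.1}
H(Z)\le H(Z_1)+H(Z_2)-H(Z_1,Z_2).
\end{equation}
For integer variables $U,V,Z$, an application of this to the pairs $(U-Z,Z-V)$ and $(U,V)$ gives
\begin{equation}\label{3.2}
H(U-V)\le H(U-Z)+H(Z-V)-H(Z\mid U,V).
\end{equation}
Finally, for independent $W,Z_1,\ldots,Z_M$, the Kaimanovich--Vershik inequality states that
\begin{equation}\label{3.3}
H(W+Z_1+\ldots+Z_M)-H(W)\le\sum_{i=1}^M\bigl(H(W+Z_i)-H(W)\bigr).
\end{equation}

Let $\bfx\in[1,P]^m$ be a random integral vector, and let $\omega$ be any random variable. We think of $\omega$ as the information revealed so far. A list of $l$ random integers from $[-A,A]$ is \emph{free} when its entropy given $(\omega,\bfx)$ takes the largest possible value $l\theta$. Suppose that a free list is split into two parts $\bfu,\bfv$, and that $\bfx=(\bfx',\bfy)$ with $I(\bfx';\bfy\mid\omega)=0$. Any of these parts may be empty. The chain rule then gives
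\begin{equation}\label{3.4}
I(\bfx',\bfu;\bfy,\bfv\mid\omega)=0.
\end{equation}
Hence an entropy that is conditional on $\omega$, and involves only functions of $(\omega,\bfx',\bfu)$, is unaltered by further conditioning on $(\bfy,\bfv)$.

A \emph{system} of length $m$ is a triple $\calS=(\omega,\bfx,\bfa)$ in which $\bfa$ is a free vector of length $m$. The \emph{value} of $\bfa$ is
$$\val{\bfa}=a_1x_1^k+\ldots+a_mx_m^k.$$
A \emph{family} of $j$ rows for $\calS$ is a free list $\calF=(\bfa_1,\ldots,\bfa_j)$ such that each $(\omega,\bfx,\bfa_i)$ has the same law as $(\omega,\bfx,\bfa)$. We write $\val{\calF}$ for the list of its values. Define
$$e_j(\calS)=\inf H(\val{\bfa_0}\mid\omega,\bfa_0,\calF,\val{\calF}),$$
the infimum being over all families $(\bfa_0,\calF)$ of $j+1$ rows. A family can always be extended by a conditionally independent row, and so $N\ge e_0\ge e_1\ge\ldots\ge0$. For a family $(\bfa_0,\calF)$ of $j+1$ rows, the triple
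$$\calS^*=\bigl((\omega,\calF,\val{\calF}),\bfx,\bfa_0\bigr)$$
is again a system, which we call a \emph{refinement} of $\calS$ by $j$ rows. Adjoining $\calF$ to a family for $\calS^*$ gives a family for $\calS$. Thus
\begin{equation}\label{3.5}
e_i(\calS^*)\ge e_{i+j}(\calS).
\end{equation}

\begin{lemma}\label{lemma3.1}
Let $\calF$ be a family of $j$ rows for $\calS$. Suppose that $\bfx=(\bfx',\bfy)$ with $I(\bfx';\bfy\mid\omega)=0$, and let $\calS'$ be the system obtained by deleting $\bfy$ and its coefficients. Then
$$\sum_{i<j}e_i(\calS')\le H(\val{\calF}\mid\omega,\calF,\bfy)\le H(\val{\calF}\mid\omega,\calF)\le je_0(\calS),$$
and
$$I(\bfy;\calF,\val{\calF}\mid\omega)\le\sum_{i<j}\bigl(e_0(\calS)-e_i(\calS')\bigr).$$
\end{lemma}

\begin{proof}
The truncated rows form a family for $\calS'$. Given $\calF$ and $\bfy$, their values carry the same information as $\val{\calF}$. The first assertion therefore follows from (\ref{3.4}) and the chain rule. The second is a consequence, because $I(\bfy;\calF\mid\omega)=0$.
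\end{proof}

The next definition expresses the idea that the values of a system are spread over a coset of an approximate group of size $P^w$, with error $d$.

\begin{definition}\label{definition3.2}
Let $0\le w\le N$, let $d>0$, and let $t$ be a natural number. The system $\calS$ is \emph{$(w,d,t)$-flat} when $e_t(\calS)\ge w-td$, and there is an integer variable $W$, conditionally independent of $(\bfx,\bfa)$ given $\omega$, such that
$$H(W\mid\omega)\ge w-d,\qquad H(W-\widetilde W\mid\omega)\le w+d,$$
and
$$H(W+\val{\bfa}\mid\omega,\bfa)\le w+d.$$
Here $\widetilde W$ is a conditionally independent copy of $W$ given $\omega$.
\end{definition}

Flat systems arise wherever the sequence $e_j$ is nearly constant. The proof includes the entropic Balog--Szemer\'edi--Gowers argument of \cite{Tao}.

\begin{lemma}\label{lemma3.3}
Suppose that $d>0$, and that the numbers $e_i=e_i(\calS)$ satisfy
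$$e_j-e_{j+2}\le d\quad\text{and}\quad e_j-e_{j+t+2}\le td.$$
Then $\calS$ has a refinement by $j+2$ rows that is $(e_j,27d,t)$-flat.
\end{lemma}

\begin{proof}
Put $w=e_j$. Choose a family $(\bfa_0,\calF)$ of $j+1$ rows such that $H(\val{\bfa_0}\mid\omega_1,\bfa_0)\le w+d$, where $\omega_1=(\omega,\calF,\val{\calF})$. Given $(\omega_1,\bfx)$, draw $\bfb_1$ and $\bfb_2$ independently from the law of $\bfa_0$. Let $(\bfb_3,\bfb_4)$ be a conditionally independent copy of $(\bfb_1,\bfb_2)$ given $(\omega_1,\bfx,\bfb_1+\bfb_2)$. Then $\bfb_1+\bfb_2=\bfb_3+\bfb_4$, and
$$H(\bfb_1,\ldots,\bfb_4\mid\omega_1,\bfx)=4m\theta-H(\bfb_1+\bfb_2\mid\omega_1,\bfx)\ge3m\theta.$$
So any three of the $\bfb_i$, together with $\calF$, form a family for $\calS$.

Write $Z_i=\val{\bfb_i}$, and condition on $\omega_1,\bfb_1,\ldots,\bfb_4$. Each $Z_i$ has entropy at most $w+d$. Any two have joint entropy at least $2w-d$, and any three at least $3w-2d$. Since $Z_1+Z_2=Z_3+Z_4$ and $Z_1-Z_3=Z_4-Z_2$, we deduce from (\ref{3.1}) that
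\begin{equation}\label{3.6}
H(Z_1+Z_2)\le w+6d\quad\text{and}\quad H(Z_1-Z_3)\le w+6d.
\end{equation}
Consequently
\begin{equation}\label{3.7}
H(Z_1\mid Z_1+Z_2)\ge w-7d\quad\text{and}\quad H(Z_1\mid Z_1+Z_2,Z_3)\ge w-9d.
\end{equation}
By (\ref{3.4}), the bounds involving only $Z_1$ and $Z_2$ remain valid when we condition on $\omega_1,\bfb_1,\bfb_2$ alone.

Put $\omega_2=(\omega_1,\bfb_1,\bfb_2,Z_1+Z_2)$. Draw $U$ from the law of $Z_1$ given $\omega_2$, conditionally independently of all else, and put $V=Z_1+Z_2-U$. Given $\omega_1,\bfb_1,\bfb_2$, the pair $(U,V)$ has the law of $(Z_1,Z_2)$, and $(Z_1,Z_2,U)$ has entropy at least $3w-8d$. Since $U-Z_1=Z_2-V$, it follows from (\ref{3.1}) that
\begin{equation}\label{3.8}
H(U-Z_1\mid\omega_2)\le4(w+d)-(3w-8d)=w+12d.
\end{equation}
Now apply (\ref{3.2}) conditionally on $(\omega_2,\bfb_3)$. Using (\ref{3.6})--(\ref{3.8}) and the independence of $U$, we obtain
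$$H(U-Z_3\mid\omega_2,\bfb_3)\le(w+12d)+(w+6d)-(w-9d)=w+27d.$$

We refine $\calS$ by the rows $\calF,\bfb_1,\bfb_2$, taking $\bfb_3$ as the new coefficient vector, and put $W=-U$. The information revealed in this refinement determines $\omega_2$. The three conditions on $W$ thus follow from (\ref{3.7}), (\ref{3.8}) and the last display. The condition on $e_t$ follows from (\ref{3.5}).
\end{proof}

Given $\omega$, take $M$ independent copies of $(\bfx,\bfa)$ and concatenate them. This gives a system $\calS^M$ of length $Mm$, whose value is the sum of the values of the copies. When $\calS$ is $(w,d,t)$-flat, we take $W$ conditionally independent of all the copies. Then (\ref{3.3}) shows that in $\calS^M$ one has
\begin{equation}\label{3.9}
H(W+\val{\bfa}\mid\omega,\bfa)-H(W\mid\omega)\le2Md\quad\text{and}\quad e_0(\calS^M)\le w+2Md.
\end{equation}
We write $\lambda_r(\calS)$ for the largest joint entropy, given $\omega$, of $r$ of the coordinates of $\bfx$. The results of \S2 bound this quantity when $d$ is very small.

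\begin{lemma}\label{lemma3.4}
Suppose that $\calS$ is $(w,d,t)$-flat. Then for every natural number $J$,
$$\lambda_1(\calS)\le w/N+B/J+7Jd.$$
\end{lemma}

\begin{proof}
We work in $\calS^J=(\omega,\bfx,\bfa)$, and denote its length by $m$. Let $(W',\bfx')$ be a conditionally independent copy of $(W,\bfx)$ given $(\omega,\bfa,W+\val{\bfa})$. Writing $z_i=x_i^k-(x_i')^k$, we have $\bfa\cdot\bfz=W'-W$. Both $W$ and $W'$ have the same law given $\omega$. On taking $Z$ in (\ref{3.2}) to be a further independent copy, we find that
$$H(\bfa\cdot\bfz\mid\omega)\le w+3d.$$
The first bound in (\ref{3.9}) says that $I(\bfx;W+\val{\bfa}\mid\omega,\bfa)\le2Jd$. Also $I(\bfa;\bfx\mid\omega)=I(\bfa;\bfx'\mid\omega)=0$. It follows that
\begin{equation}\label{3.10}
I(\bfx;\bfx',\bfa\mid\omega)\le2Jd\quad\text{and}\quad H(\bfa\mid\omega,\bfx,\bfx')\ge m\theta-2Jd.
\end{equation}
Let $\mu$ be the limit of the expectation of $\log T(\bfz)/\log P$. Given $\bfz$ and $\bfa\cdot\bfz$, there are at most $A^m/T(\bfz)$ possibilities for $\bfa$. Hence $m\theta-2Jd\le w+3d+m\theta-\mu$, so that $\mu\le w+5Jd$.

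Select from each of the $J$ copies a coordinate attaining $\lambda_1(\calS)$. By (\ref{3.10}), these coordinates have joint entropy at least $J\lambda_1(\calS)-2Jd$ given $(\omega,\bfx')$. On the other hand, the set $\calQ$ attached to $\bfz$ by Lemma \ref{lemma2.2} has entropy at most $B$, and $x_i^k\in(x_i')^k+\calQ$ for every $i$. The same joint entropy is therefore at most $B+J\mu/N$, and the lemma follows.
\end{proof}

\section{Replication}
The number $B$ grows without bound as $\theta\to0$, whereas Lemma \ref{lemma3.3} will at first give only a moderately small $d$. We now show that $d$ can be reduced indefinitely at a bounded total cost. Put $K=12000$. The first step is to show that about $t$ copies of a flat system support about $Kt/2$ nearly independent values.

\begin{lemma}\label{lemma4.1}
Let $\calS$ be $(w,d,t)$-flat, where $t=KL$ and $L$ is a natural number with $2^Ld\ge N$. Then for $M\in\{t,t+K\}$ and $0\le j<Kt/2$, one has
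$$w-7td\le e_j(\calS^M)\le w+4td.$$
\end{lemma}

\begin{proof}
The upper bound is contained in (\ref{3.9}). For the lower bound, let $K\le M\le2t$, and let $(\bfa_0,\calF)$ be a family of $j+1$ rows for $\calS^M$. Put
$$E=H(\val{\bfa_0}\mid\omega,\bfa_0,\calF,\val{\calF}).$$
Let $\bfy$ consist of the variables in the last $K$ copies. For each such copy $i$, and for $1\le l\le t$, form $\bfa_{il}$ from $\bfa_0$ by redrawing its $i$-th block. The new block is drawn from the law of the old one given $\omega,\bfx,\calF$ and the other blocks of $\bfa_0$, and the $Kt$ draws are conditionally independent. Then $(\omega,\bfx,\calF,\bfa_{il})$ has the law of $(\omega,\bfx,\calF,\bfa_0)$. Moreover, the list made up of $\calF$, $\bfa_0$ and the new blocks is free. In the rest of this paragraph we condition on $\omega$ and on this list. Let $G$ be the list of the differences $\val{\bfa_{il}}-\val{\bfa_0}$, which is a function of $\bfy$. By subadditivity,
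$$(Kt+1)E\ge H(G,\val{\bfa_0}\mid\val{\calF})\ge H(G)+H(\val{\bfa_0},\val{\calF}\mid\bfy)-H(\val{\calF}).$$
For each $i$, the $i$-th block of $\bfa_0$ and its $t$ replacements form a family for $\calS$. The corresponding $t$ differences have entropy at least $e_1(\calS)+\ldots+e_t(\calS)$, as one sees by conditioning on the value of the original block. By (\ref{3.4}), these entropies add over $i$, so that $H(G)\ge Kt(w-td)$. Lemma \ref{lemma3.1} and (\ref{3.9}) bound the other two terms, and we obtain
$$(Kt+1)E\ge Kt(w-td)+(j+1)e_j(\calS^{M-K})-j(w+2Md).$$
Here $e_j(\calS^0)$ is interpreted as $0$.

Write $u_M=\max\{0,w-e_j(\calS^M)\}$. Taking the infimum over families, and recalling that $j+1\le Kt/2$ and $M\le2t$, we find that
$$u_M\le3td+\tfrac12u_{M-K}.$$
Since $u_0\le N$, it follows that $u_{iK}\le6td+2^{-i}N$ for $i\le L+1$. For $i=L$ and $i=L+1$, this is at most $7td$.
\end{proof}

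\begin{lemma}\label{lemma4.2}
Under the hypotheses of Lemma \ref{lemma4.1}, there is a $(w^*,d/2,t+K)$-flat system $\calS^*$ with
$$w^*\le w+4td\quad\text{and}\quad\lambda_r(\calS^*)\ge\lambda_r(\calS)-6Kt^2d,$$
for every $r$ not exceeding the length of $\calS$.
\end{lemma}

\begin{proof}
Put $t^*=t+K$ and $e_j=e_j(\calS^{t^*})$. For $i\le t^*+2$, Lemma \ref{lemma4.1} gives
$$\sum_{0\le j<Kt/4}(e_j-e_{j+i})\le11itd.$$
Hence some $j<Kt/4$ satisfies
$$(e_j-e_{j+2})+(e_j-e_{j+t^*+2})/t^*\le220d/K\le d/54.$$
By Lemma \ref{lemma3.3}, the system $\calS^{t^*}$ has a refinement $\calS^*$ by $j+2$ rows that is $(e_j,d/2,t^*)$-flat, and $e_j\le w+4td$. Apply Lemma \ref{lemma3.1} to these rows, with $\bfy$ the variables in the last $K$ copies. By Lemma \ref{lemma4.1}, the information that they and their values give about $\bfy$ is at most $11(j+2)td\le6Kt^2d$. The bound for $\lambda_r(\calS^*)$ follows on considering coordinates in the last copy.
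\end{proof}

\begin{lemma}\label{lemma4.3}
Under the same hypotheses, one has
$$\lambda_r(\calS)\le r(w+16td)/N+72Kt^2d.$$
\end{lemma}

\begin{proof}
The system $\calS^*$ satisfies the hypotheses with $L+1$ and $d/2$ in place of $L$ and $d$, so Lemma \ref{lemma4.2} may be iterated. After $i$ steps we have a $(w_i,2^{-i}d,t+iK)$-flat system $\calS_i$, and $t+iK\le(i+1)t$. Since $\sum_{i\ge0}(i+1)2^{-i}=4$ and $\sum_{i\ge0}(i+1)^22^{-i}=12$, we have
$$w_i\le w+16td\quad\text{and}\quad\lambda_r(\calS)\le r\lambda_1(\calS_i)+72Kt^2d.$$
Apply Lemma \ref{lemma3.4} to $\calS_i$, let $i\to\infty$, and then let $J\to\infty$.
\end{proof}

We can now show that the values of a typical form are well spread. Put $\eta=1/(200k^2)$. A pair of integral vectors $\bfx\in[1,P]^m$ and $\bfa\in[-A,A]^m$ is \emph{heavy} when
$$R_\bfa(a_1x_1^k+\ldots+a_mx_m^k)>P^{m+\eta}/X.$$

\begin{theorem}\label{theorem4.4}
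There is a natural number $s_0\ll k(\log k)^2$, with an absolute implicit constant, and a number $\tau=\tau(k,\theta)>0$, such that for large $P$ there are at most $A^{s_0}P^{s_0-\tau}$ heavy pairs of length $s_0$.
\end{theorem}

\begin{proof}
Let $L$ be the least natural number with $2^L\ge100KL(k+1)/\eta$, and put
$$t=KL,\qquad\gamma=10^{-4}/t,\qquad r=8Kt(k+1)+1,\qquad s_0=Lr+1.$$
Then $L\ll\log k$ and $s_0\ll k(\log k)^2$, with absolute constants. If the theorem is false, there is a sequence of $P$ along which the heavy pairs of length $s_0$ number $A^{s_0}P^{s_0-o(1)}$. We work along this sequence.

Call a system of length $m$ \emph{initial} when $\omega$ is constant and $H(\bfx)=m$. Define
$$D_j(m)=N-\inf e_j(\calS)\quad\text{and}\quad\Psi(m)=\max_{j\ge0}\,\exp(-\gamma j)D_j(m),$$
the infimum being over initial systems of length $m$. Plainly $\Psi(m)\le N$. A uniformly random heavy pair defines an initial system. For each $\bfa$, its value has at most $XP^{-\eta}$ possibilities. Hence $\Psi(s_0)\ge D_0(s_0)\ge\eta$. We claim that
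\begin{equation}\label{4.1}
\Psi(m-r)>2\Psi(m)\quad\text{whenever $m>r$ and $\Psi(m)\ge\eta$}.
\end{equation}
This yields $\Psi(1)>2^L\eta>N$, a contradiction that proves the theorem.

Suppose that (\ref{4.1}) fails for some $m$. Let $j$ attain the maximum defining $\Psi(m)$, and put $D=D_j(m)$. Then $D\ge\eta$, and for all $i\ge0$ we have
\begin{equation}\label{4.2}
D_{j+i}(m)\le\exp(\gamma i)D\quad\text{and}\quad D_i(m-r)\le2\exp(\gamma(i-j))D.
\end{equation}
Choose an initial system $\calS$ of length $m$ for which $w=e_j(\calS)$ is at most $N-D+\gamma D$. For $i\le t+2$, the first bound in (\ref{4.2}) gives
$$e_j(\calS)-e_{j+i}(\calS)\le(2i+1)\gamma D.$$
Lemma \ref{lemma3.3} therefore applies with $5\gamma D$ in place of $d$. It supplies a refinement $\calS^*$ by $j+2$ rows that is $(w,d,t)$-flat, where $d=135\gamma D$. Our choice of parameters ensures that
$$2^Ld\ge N,\qquad w+16td\le N-D/2,\qquad72Kt^2d\le KtD.$$
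Thus Lemma \ref{lemma4.3} shows that
$$\lambda_r(\calS^*)\le r-rD/(2N)+KtD.$$

For a lower bound, let $\bfy$ consist of the last $r$ coordinates of $\bfx$. Since $H(\bfx)=m$, we have $H(\bfy)=r$ and $I(\bfx';\bfy)=0$, and deleting $\bfy$ leaves an initial system. By Lemma \ref{lemma3.1} and the second bound in (\ref{4.2}),
$$\lambda_r(\calS^*)\ge r-\sum_{i<j+2}D_i(m-r)\ge r-3D/\gamma\ge r-3KtD.$$
The two estimates imply that $r\le8KtN$, contrary to the definition of $r$. This establishes (\ref{4.1}).
\end{proof}

\section{The Hardy--Littlewood method}
We choose $C$ so large that the hypothesis of Theorem \ref{theorem1.1} gives $s=u+2s_0$ with $u\ge4k$. The first $u$ variables will supply cancellation, and the others are divided into two blocks of length $s_0$. Put
$$Y=P^{1/100},\qquad Q=Y^3,\qquad\sigma=\min\{\tau/4,1/100\},$$
and
$$\phi_c(q,\beta)=\bigl((q,c)/q\bigr)^{1/k}(1+|c\beta|P^k)^{-1/k}.$$
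We call a vector $\bfc$ with $0<|c_j|\le A$ \emph{good} when the following conditions hold:
\begin{itemize}
\item[(a)] one has $(c_1,c_2)\le Y$ and $|c_1|\ge A/Y$;
\item[(b)] for each block, at most $P^{s_0-2\sigma}$ vectors $\bfx$ form a heavy pair with the coefficients of that block;
\item[(c)] one has
$$\sum_{q=1}^\infty q\int_\dbR(q+X|\beta|)\prod_{j=1}^u\phi_{c_j}(q,\beta)\d\beta\le P^\sigma/X.$$
\end{itemize}

\begin{lemma}\label{lemma5.1}
All but $O(A^sP^{-\sigma})$ of the vectors $\bfc$ are good.
\end{lemma}

\begin{proof}
Condition (a) fails for $O(A^s/Y)$ vectors, and by Theorem \ref{theorem4.4} condition (b) fails for $O(A^sP^{2\sigma-\tau})$ vectors. Since $2/k<1$, we have
$$\sum_{0<|c|\le A}(q,c)^{2/k}\ll Aq^\eps,\qquad\sum_{0<|c|\le A}(1+|c\beta|P^k)^{-2/k}\ll A(1+X|\beta|)^{-2/k}.$$
By Cauchy's inequality, the mean of $\phi_c(q,\beta)$ is $O(q^{\eps-1/k}(1+X|\beta|)^{-1/k})$. As $u\ge4k$, the left hand side in (c) has mean $O(1/X)$. Hence (c) fails for $O(A^sP^{-\sigma})$ vectors.
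\end{proof}

Fix a good vector $\bfc$, and write
$$f(\alpha)=\sum_{1\le x\le P}e(\alpha x^k)\quad\text{and}\quad F(\alpha)=f(c_1\alpha)\cdots f(c_u\alpha).$$
For $i=1,2$, let $G_i(\alpha)$ be the product of the $f(c_j\alpha)$ over the $i$-th block, with the terms belonging to heavy pairs removed. By orthogonality, the integral
$$R^*(n)=\int_0^1F(\alpha)G_1(\alpha)G_2(\alpha)e(-\alpha n)\d\alpha$$
counts the solutions of (\ref{1.1}) in which neither block is heavy. In view of (b),
\begin{equation}\label{5.1}
R^*(n)\le R_\bfc(n)\quad\text{and}\quad\sum_n\bigl(R_\bfc(n)-R^*(n)\bigr)\le2P^{s-2\sigma}.
\end{equation}
Let $\grM$ be the union of the disjoint arcs $|\alpha-a/q|\le Q/X$ in $\dbR/\dbZ$, with $1\le a\le q\le Q$ and $(a,q)=1$. Let $\grm$ be its complement.

\begin{lemma}\label{lemma5.2}
One has
$$\int_\grm|F(\alpha)G_1(\alpha)G_2(\alpha)|\d\alpha\le P^{s-\eta}/X.$$
\end{lemma}

\begin{proof}
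We use Weyl's inequality in the form \cite[Theorem 5]{Bou}. This asserts that when $(a,q)=1$ and $|\xi-a/q|\le q^{-2}$, one has
$$f(\xi)\ll P^{1+\eps}(q^{-1}+P^{-1}+qP^{-k})^{1/(k(k-1))}.$$
Suppose that $|f(c_i\alpha)|>P^{1-2\eta}=PY^{-1/k^2}$ for both $i=1$ and $i=2$. By Dirichlet's theorem, there are coprime $a_i,q_i$ with $1\le q_i\le P^k/Y$ and $|q_ic_i\alpha-a_i|\le YP^{-k}$. Weyl's inequality forces $q_i\le Y$. Therefore
$$|a_1q_2c_2-a_2q_1c_1|\le2AY^2P^{-k}<1,$$
and the fractions $a_i/(q_ic_i)$ are equal. Write their common value as $a/q$ in lowest terms. By (a), we have $q\le q_1q_2(c_1,c_2)\le Q$ and $|\alpha-a/q|\le Y^2/X$, so that $\alpha\in\grM$. Thus $|F(\alpha)|\le P^{u-2\eta}$ on $\grm$.

Since the heavy pairs have been removed, Parseval's identity gives
$$\int_0^1|G_i(\alpha)|^2\d\alpha\le P^{2s_0+\eta}/X,$$
and the lemma follows from Schwarz's inequality.
\end{proof}

\begin{lemma}\label{lemma5.3}
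Uniformly in $n$ and in good $\bfc$, one has
$$\int_\grM F(\alpha)G_1(\alpha)G_2(\alpha)e(-\alpha n)\d\alpha=\grS_\bfc(n)\grJ_\bfc(n)+O(P^{s-\sigma}/X).$$
\end{lemma}

\begin{proof}
Let $\alpha=a/q+\beta$ lie on an arc of $\grM$, and let $0<|c|\le A$. Splitting the sum into classes modulo $q$ gives
\begin{equation}\label{5.2}
f(c\alpha)=q^{-1}S(q,ca)v(c\beta)+O(Q^2).
\end{equation}
We have $S(q,a)\ll q^{1-1/k}$ for $(a,q)=1$, and $v(\beta)\ll P(1+|\beta|P^k)^{-1/k}$ (see \cite[Theorems 4.2 and 7.3]{Vau}). The main term in (\ref{5.2}) is therefore $O(P\phi_c(q,\beta))$. The measure of $\grM$ is $O(Q^3/X)$, and so (c) yields
$$\int_\grM|F(\alpha)|\d\alpha\ll P^{u+\sigma}/X.$$
By (b), we may thus restore the heavy terms to $G_1$ and $G_2$ at a cost of $O(P^{s-\sigma}/X)$. We then replace each of the $s$ sums $f(c_j\alpha)$ by the main term in (\ref{5.2}), at a cost of $O(P^{s-1}Q^5/X)$. Finally, we extend the sum over $q$ and the integral over $\beta$ to infinity. The added terms have $q+X|\beta|>Q$, so by (c) they contribute $O(P^{s+\sigma}/(QX))$. Each of these errors is $O(P^{s-\sigma}/X)$.
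\end{proof}

Put $\delta_1=\min\{\sigma,\eta\}$. Lemmas \ref{lemma5.2} and \ref{lemma5.3} show that for every good $\bfc$ and every integer $n$,
$$R^*(n)=\grS_\bfc(n)\grJ_\bfc(n)+O(P^{s-\delta_1}/X).$$
Together with the first part of (\ref{5.1}), this proves (\ref{1.3}) for any $\delta<\delta_1$. When $|n|>sX$, both $R_\bfc(n)$ and $\grJ_\bfc(n)$ vanish, the latter by Fourier inversion. Summing over $|n|\le sX$ and using the second part of (\ref{5.1}), we obtain (\ref{1.2}). Lemma \ref{lemma5.1} bounds the number of exceptional $\bfc$, and Theorem \ref{theorem1.1} follows.

The two restrictions noted in \S1 can now be located. Although heavy pairs are rare, our argument does not prevent their values from accumulating on a few integers $n$, and this is why it gives no upper bound for an individual $n$. The hypothesis that $A$ be a power of $P$ is what bounds the rank in Lemma \ref{lemma2.2}. For bounded coefficients, one would need to control powers in progressions whose rank is as large as $\log P$.

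\end{document}
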